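\documentclass{amsart}

\usepackage{amssymb}
\usepackage{amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}
\renewcommand{\labelenumi}{\rm (\roman{enumi})}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}

\title[Parameter shifts and the $C^r$ connecting lemma]{Parameter shifts and the $C^r$ connecting lemma for partially hyperbolic classes}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove the $C^r$ connecting lemma for pseudo-orbits, $1\leq r\leq\infty$, on every partially hyperbolic chain recurrence class whose center is a dominated sum of line bundles with invariant orientations.
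For non-wandering points, the $C^r$ closing lemma holds even if two of these bundles have no invariant orientation.
\end{abstract}

\maketitle

\section{Introduction}\label{S1}

This paper is concerned with the problem of turning a pseudo-orbit of a diffeomorphism into a true orbit with the same ends by a $C^r$-small perturbation.
For $r=1$, this is the subject of the closing lemma of Pugh \cite{Pu}, the connecting lemma of Hayashi \cite{Ha} and the connecting lemma for pseudo-orbits of Bonatti and Crovisier \cite{BC}.
Their perturbations are concentrated in small boxes and need not be $C^2$-small.
For $r\geq 2$, even the closing of a non-wandering orbit is the tenth problem on Smale's list \cite{Sm}.
We solve the connecting problem, for all $r$, on partially hyperbolic chain recurrence classes whose center splits into invariantly oriented lines.

Centers which split into lines are typical away from homoclinic tangencies.
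Crovisier, Sambarino and Yang \cite{CSY} showed that, for a $C^1$-generic diffeomorphism which cannot be approximated by ones with a tangency, every chain recurrence class is partially hyperbolic with a center of this form.
The number of lines may be arbitrary.
The closest $C^r$ perturbation results known to us assume that the whole manifold is partially hyperbolic and that the center is a single line.
In that setting Gan and Shi \cite{GS} proved the $C^r$ closing lemma for non-wandering points.
Shi and Wang \cite{SW} then treated pseudo-orbits, when the diffeomorphism preserves an orientation of the center and is dynamically coherent and plaque expansive.
The last two hypotheses concern invariant foliations, which need not exist \cite{HHU, BGHP}.
Our results require no foliation, allow any number of center lines, and apply to a single class.
We begin with a quantitative statement.\\

\noindent{\bf Theorem A}
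{\it
Let $\Lambda$ be a chain recurrence class of $f$, or the whole manifold.
Suppose that $\Lambda$ is partially hyperbolic and that its center is a dominated sum of $k$ invariantly oriented lines.
Then $f$ belongs to a $k$-parameter family $\{f_\tau\}$ with the following property.
\begin{itemize}
\item
For any $\delta$-pseudo-orbit of $f$ with ends in $\Lambda$, some $f_\tau$ with $|\tau|=O(\delta)$ has an orbit of the same length whose ends are $O(\delta)$-close to the given ones.
If the pseudo-orbit is closed, the orbit can be taken periodic.
\end{itemize}
}

\medskip

The idea comes from the parameter-shifted shadowing property, which Kiriki and Soma \cite{KS} proved for Lorenz maps and which goes back to Coven, Kan and Yorke \cite{CKY} and Nusse and Yorke \cite{NY}.
In \cite{KS}, the map is shifted by a fixed multiple of the size of the jumps.
Since its branches are increasing, the shift and the jumps are carried along an orbit by the same positive factors, and so the shift prevails.
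We make this comparison in each center line separately, at the level of the variational equation.
It does not depend on the size of the factors, so the center need not expand.
We then switch the jumps off continuously while adjusting the shift, without constructing any center curve.
A push along an oriented center is also the perturbation used in \cite{GS, SW}; for flows on surfaces it goes back to Peixoto \cite{Pe}.

A localized form of Theorem A leads to the main result.\\

\noindent{\bf Theorem B}
{\it
On any set $\Lambda$ as in Theorem A, the connecting lemma for pseudo-orbits holds in the $C^r$ topology for $1\leq r\leq \infty$, both for points and for invariant manifolds of hyperbolic periodic orbits.\\
}

It follows that, on such classes, several of the main $C^1$-generic properties in \cite{BC} are $C^r$-generic.
Periodic points accumulate on every point of the class, a class with a periodic point is a homoclinic class, and the conjecture of Hurley \cite{Hu} on the basins of quasi-attractors holds.
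For non-wandering points we need fewer orientations.\\

\noindent{\bf Theorem C}
{\it
The $C^r$ closing lemma holds at every non-wandering point of a partially hyperbolic chain recurrence class whose center is a dominated sum of lines, at most two of which have no invariant orientation.\\
}

In particular, no orientation is needed if the center consists of one or two lines.
Section \ref{S2} contains the definitions and the exact statements.

\section{Preliminaries}\label{S2}

Let $M$ be a closed smooth Riemannian manifold and $f\in\Diff^r(M)$, where $r$ is a positive integer or $\infty$.

\begin{definition}
A sequence $x_0,\dots,x_n$ with $n\geq 1$ is a \textit{$\delta$-pseudo-orbit} if $d(f(x_j),x_{j+1})\leq\delta$ for $0\leq j<n$.
It has a \textit{jump} at $j$ if $f(x_j)\neq x_{j+1}$.
We write $x\dashv y$ if there is a $\delta$-pseudo-orbit from $x$ to $y$ for every $\delta>0$.
A compact invariant set $\Lambda$ is \textit{chain convex} if $x,y\in\Lambda$ and $x\dashv z\dashv y$ imply $z\in\Lambda$.
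\end{definition}

If $x\dashv x$, the set $C=\{y;\ x\dashv y\dashv x\}$ is a \textit{chain recurrence class}.
It is a \textit{quasi-attractor} if $x\dashv y$ implies $y\in C$.
Every chain recurrence class is chain convex, and so is $M$.

\begin{definition}
A compact invariant set $\Lambda$ is \textit{partially hyperbolic with split center} if it has a continuous $Df$-invariant splitting
\begin{equation}\label{splitting}
T_\Lambda M=E^s\oplus E^1\oplus\cdots\oplus E^k\oplus E^u,\qquad \dim E^1=\cdots=\dim E^k=1,
\end{equation}
such that, for some $N\geq 1$, any unit vectors $u,v$ at a point of $\Lambda$ satisfy the following.
\begin{enumerate}
\item $|Df^Nu|\leq 1/2$ if $u\in E^s$, and $|Df^{-N}v|\leq 1/2$ if $v\in E^u$.
\item $|Df^Nu|\leq |Df^Nv|/2$ if $u$ lies in a summand of (\ref{splitting}) and $v$ in a later one.
\end{enumerate}
The bundles $E^s,E^u$ may be zero.
We call $E^i$ \textit{untwisted} if it has a continuous orientation preserved by $Df$, and \textit{twisted} otherwise.
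\end{definition}

For a smooth vector field $Z$ on $M$, put
$$f_Z(x)=\exp_{f(x)}Z(f(x)).$$
If $Z$ is $C^1$-small, then $f_Z=h\circ f$, where $h$ is a diffeomorphism which is the identity outside $\supp Z$.
When $Z\to 0$ in a finite-dimensional space of smooth vector fields, $f_Z\to f$ in $\Diff^r(M)$.
For vector fields $X_1,\dots,X_k$ and $\tau\in\mathbb{R}^k$, we write $X_\tau=\sum_i\tau_iX_i$ and $|\tau|=\max_i|\tau_i|$.

In these terms, Theorem A reads as follows.

\begin{theorem}[Parameter-shifted connections]\label{Th1}
Let $\Lambda$ be chain convex and partially hyperbolic with split center, and let all $E^i$ be untwisted.
Then there are smooth vector fields $X_1,\dots,X_k$ and constants $K,\sigma,\delta_0>0$ with the following property.
For any $0<\delta\leq\delta_0$ and any $\delta$-pseudo-orbit $x_0,\dots,x_n$ whose ends are within distance $\sigma$ of $\Lambda$, there are $\tau\in\mathbb{R}^k$ and an orbit $z_0,\dots,z_n$ of $f_{X_\tau}$ such that
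\begin{equation}\label{ends}
|\tau|,\ d(z_0,x_0),\ d(z_n,x_n)\leq K\delta.
\end{equation}
If $x_n=x_0$, one can take $z_n=z_0$.
\end{theorem}

\begin{remark}[Absence of shadowing between the ends]
The constants do not depend on $n$, but $d(z_j,x_j)$ cannot be controlled for the other values of $j$.
The identity of the circle satisfies the hypotheses with $k=1$.
Its pseudo-orbits may go once around the circle and then come back the other way, and no orbit of a nearby diffeomorphism does so.
\end{remark}

For a hyperbolic periodic point $p$, we denote by $W^s(p)$ and $W^u(p)$ the stable and unstable manifolds of its orbit.
The \textit{homoclinic class} $H(p)$ is the closure of the set of their transverse intersections; it includes the orbit of $p$.
The next two theorems make up Theorem B and its consequences.

\begin{theorem}[$C^r$ connecting lemma for pseudo-orbits]\label{Th2}
Let $\Lambda$ be as in Theorem \ref{Th1}, and let $\mathcal{N}$ be a neighborhood of $f$ in $\Diff^r(M)$.
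\begin{enumerate}
\item
If $x,y\in\Lambda$ and $x\dashv y$, then $g^n(x)=y$ for some $g\in\mathcal{N}$ and $n\geq 1$.
\item
If $p,q\in\Lambda$ are hyperbolic periodic points with distinct orbits and $p\dashv q$, then there is $g\in\mathcal{N}$, equal to $f$ near these orbits, for which $W^u(p)$ meets $W^s(q)$.
\end{enumerate}
\end{theorem}

\begin{theorem}[$C^r$-generic properties]\label{Th3}
There is a residual set $\mathcal{R}\subset\Diff^r(M)$, and for each $f\in\mathcal{R}$ a residual set $M_f\subset M$, with the following property.
Let $C$ be a chain recurrence class of $f\in\mathcal{R}$ which is partially hyperbolic with split center, all $E^i$ being untwisted.
\begin{enumerate}
\item Every point of $C$ is a limit of periodic points of $f$.
\item If $C$ contains a periodic point $p$, then $C=H(p)$.
\item If $x\in M_f$ and $\omega(x)\subset C$, then $\omega(x)=C$ and $C$ is a quasi-attractor.
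In particular, $f$ is transitive if $C=M$.
\item If $C$ contains periodic points with different unstable dimensions, then $f$ is a $C^r$ limit of diffeomorphisms with a heterodimensional cycle between their continuations.
\end{enumerate}
\end{theorem}

Finally, we give the exact form of Theorem C.

\begin{theorem}[$C^r$ closing lemma]\label{Th4}
Let $\Lambda$ be chain convex and partially hyperbolic with split center, and let at most two of the $E^i$ be twisted.
Then any non-wandering point $x\in\Lambda$ of $f$ is periodic for diffeomorphisms arbitrarily $C^r$-close to $f$.
\end{theorem}

\begin{remark}
The case $k=1$, $\Lambda=M$ of Theorem \ref{Th4} is the theorem of Gan and Shi \cite{GS}.
We do not know whether Theorem \ref{Th2} holds with a twisted bundle, nor whether Theorem \ref{Th4} holds with three of them.
Classes with no splitting (\ref{splitting}) are outside the reach of our method.
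\end{remark}

\section{Parameter-shifted connections}\label{S3}

Let $\Lambda$ be chain convex and partially hyperbolic with split center.
Extend (\ref{splitting}) to a continuous splitting over a compact neighborhood of $\Lambda$, and extend the invariant orientations of the untwisted bundles as well.
Two subspaces of a tangent space are \textit{$\eta$-close} if their unit spheres are within Hausdorff distance $\eta$.
Fix $L\geq 1$ and a small $\eta>0$ such that the projections of any splitting $\eta$-close to the extended one have norm at most $L$, and
\begin{equation}\label{eta}
6kL\eta\leq 1.
\end{equation}

We use the persistence of partial hyperbolicity in the following form.
It is the usual consequence of the cone field criterion, see \cite[Appendix B]{BDV}.
That criterion involves a bounded number of iterates and is open, so it applies to a sequence of maps just as to a single map.

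\begin{lemma}\label{cones}
There are a neighborhood $V$ of $\Lambda$, a $C^1$ neighborhood $\mathcal{U}$ of $f$, and constants $C_0>0$, $0<\lambda<1$ with the following property.
Suppose that $g_j\in\mathcal{U}$ and $z_{j+1}=g_j(z_j)\in V$ for all $j\in\mathbb{Z}$, and put $A_j=Dg_j(z_j)$.
Then there are splittings
$$T_{z_j}M=E^s_j\oplus E^1_j\oplus\cdots\oplus E^k_j\oplus E^u_j,$$
invariant under the maps $A_j$ and $\eta$-close to the extended splitting, such that
$$\|A_{j+m-1}\cdots A_j|E^s_j\|,\ \|(A_{j+m-1}\cdots A_j|E^u_j)^{-1}\|\leq C_0\lambda^m\qquad (m\geq 0).$$
If $(g_j,z_j)$ has period $n$, so do the splittings.
\end{lemma}

Orientations of nearby lines will be identified.
We take $\eta$, $V$ and $\mathcal{U}$ so small that the following holds whenever $g\in\mathcal{U}$ and $z,g(z)\in V$.
The map $Dg(z)$ sends every line $\eta$-close to $E^i(z)$ to a line near $E^i(g(z))$.
Thus it \textit{transports} orientations of $E^i(z)$ to orientations of $E^i(g(z))$, continuously in $g$ and $z$.
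If $E^i$ is untwisted, this transport preserves the chosen orientation.

\begin{lemma}\label{stay}
If $\sigma>0$ is small, then $V$ contains every $2\sigma$-pseudo-orbit whose ends are within distance $2\sigma$ of $\Lambda$.
\end{lemma}

\begin{proof}
Otherwise, let $\sigma\to 0$ and take limits of the two ends and of a point outside $V$.
This gives $x,y\in\Lambda$ and $z\notin\Lambda$ with $x\dashv z\dashv y$.
\end{proof}

Fix a finite-dimensional space $\mathcal{Y}$ of smooth vector fields whose values span every tangent space, and give it the supremum norm.
There is $C_1>0$ such that, whenever $d(f(z),z')$ is small,
\begin{equation}\label{jumpfield}
f_Z(z)=z'\quad\mbox{for some } Z\in\mathcal{Y}\mbox{ with } \|Z\|\leq C_1\,d(f(z),z').
\end{equation}
Fix $\sigma$ as in Lemma \ref{stay}, and so small that the map $f_Z$ in (\ref{jumpfield}) exists and lies in $\mathcal{U}$ when $d(f(z),z')\leq 2\sigma(1+\|Df\|)$.
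A finite sequence $z_{j+1}=g_j(z_j)$ in $V$, with $g_j\in\mathcal{U}$ and with ends within $2\sigma$ of $\Lambda$, can then be continued in both directions by jumping to orbits in $\Lambda$.
Hence Lemma \ref{cones} applies to it.

Our perturbations will be cut off by a smooth function $\chi:M\to[0,1]$.
A pseudo-orbit is \textit{subordinate to $\chi$} if $\chi(f(x_j))=1$ whenever it has a jump at $j$.
Let $p\in\Lambda$ be a hyperbolic periodic point whose orbit misses $\supp\chi$.
We denote by $D^u(p)$ a compact disk neighborhood of $p$ in $W^u(p)$ which, together with all its backward iterates, lies in $V\setminus\supp\chi$.
The disk $D^s(p)$ is defined in the same way with forward iterates.
These disks remain in the unstable and stable manifolds of $p$ for all diffeomorphisms $f_{\chi Z}$.

\begin{proposition}\label{main}
Suppose that all $E^i$ are untwisted.
Let $X_i$ be a smooth vector field on $M$ which differs on $V$ by at most $\eta$ from the positive unit vector of $E^i$.
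There is $K>0$, and for each $\chi$ there is $\delta_\chi>0$, with the following property.

Let $0<\delta\leq\delta_\chi$, and let $x_0,\dots,x_n$ be a $\delta$-pseudo-orbit subordinate to $\chi$, with at least one jump and with ends within $\sigma$ of $\Lambda$.
Then there are $\tau\in\mathbb{R}^k$ and an orbit $z_0,\dots,z_n$ of $f_{\chi X_\tau}$ which meets $\supp\chi$ and satisfies {\rm (\ref{ends})}.
Moreover, one can impose either {\rm (i)} or {\rm (ii)}.
\begin{enumerate}
\item
If $x_n=x_0$, then $z_n=z_0$.
\item
If $x_0\in D^u(p)$ and $d(x_0,\partial D^u(p))>K\delta$, then $z_0\in D^u(p)$.
If $x_n\in D^s(q)$ and $d(x_n,\partial D^s(q))>K\delta$, then $z_n\in D^s(q)$.
\end{enumerate}
\end{proposition}

The proof rests on a linear problem.
Consider a sequence as in Lemma \ref{cones}, a set $I\subset\{1,\dots,k\}$, numbers $\chi_0,\dots,\chi_{n-1}\in[0,1]$ which are not all zero, and vectors $v^i_j\in T_{z_{j+1}}M$ for $i\in I$ and $0\leq j<n$.
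We assume the following positivity condition.
\begin{itemize}
\item[(P)]
For each $i\in I$ there are unit vectors $e^i_j\in E^i_j$, $0\leq j\leq n$, such that $A_je^i_j=a^i_je^i_{j+1}$ with $a^i_j>0$, and $|v^i_j-e^i_{j+1}|\leq 3\eta$ whenever $\chi_j>0$.
\end{itemize}
Given $b_j\in T_{z_{j+1}}M$, we look for $\theta\in\mathbb{R}^I$ and $\xi_j\in T_{z_j}M$ with
\begin{equation}\label{linear}
\xi_{j+1}=A_j\xi_j+\chi_j\sum_{i\in I}\theta_iv^i_j+b_j\qquad(0\leq j<n).
\end{equation}

\begin{lemma}\label{shift}
Under {\rm (P)}, the following hold for arbitrary $b_0,\dots,b_{n-1}$.
\begin{enumerate}
\item
If $I=\{1,\dots,k\}$, then {\rm (\ref{linear})} has a solution with $\xi_0\in E^u_0$ and $\xi_n\in E^s_n$.
\item
If the sequence has period $n$ and $A_{n-1}\cdots A_0$ reverses the orientation of $E^i_0$ for every $i\notin I$, then {\rm (\ref{linear})} has a solution with $\xi_n=\xi_0$.
\end{enumerate}
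If $|b_j|\leq\beta\chi_j$ for all $j$, these solutions satisfy $|\theta|\leq C_2\beta$.
If in addition $I=\{1,\dots,k\}$, they satisfy $|\xi_0|,|\xi_n|\leq C_2\beta$.
Here $C_2$ depends only on $k,L,C_0,\lambda$.
\end{lemma}

\begin{proof}
Put $c_j=\chi_j\sum_{l\in I}\theta_lv^l_j+b_j$.
Since the splitting is invariant, (\ref{linear}) can be solved in each summand separately once $\theta$ is chosen.

For $i\in I$, let $[w]_i$ denote the coordinate of $w\in T_{z_j}M$ along $e^i_j$.
We impose $[\xi_0]_i=[\xi_n]_i=0$.
This is possible exactly when
\begin{equation}\label{balance}
\sum_{j=0}^{n-1}w^i_j\,[c_j]_i=0,\qquad\mbox{where}\quad w^i_j=a^i_{j+1}\cdots a^i_{n-1}>0.
\end{equation}
After division by $S_i=\sum_jw^i_j\chi_j>0$, the system (\ref{balance}) becomes $B\theta=-\bar b$, with
$$B_{il}=\frac{1}{S_i}\sum_jw^i_j\chi_j\,[v^l_j]_i,\qquad \bar b_i=\frac{1}{S_i}\sum_jw^i_j\,[b_j]_i.$$
The entry $B_{il}$ is a weighted mean of the numbers $[v^l_j]_i$ with $\chi_j>0$.
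By (P) and (\ref{eta}), it differs from the corresponding entry of the identity matrix by at most $3L\eta\leq 1/(2k)$.
Hence $B$ is invertible, and $\|B^{-1}\|\leq 2$ for the maximum norm.
This determines $\theta$.
If $|b_j|\leq\beta\chi_j$, then $|\bar b_i|\leq L\beta$, whatever the weights are.
In that case $|\theta|\leq 2L\beta$ and $|c_j|\leq(4kL+1)\beta$.

For $i\notin I$ we are in case (ii).
The multiplier of $A_{n-1}\cdots A_0$ on $E^i_0$ is negative, and so differs from $1$.
Hence the $E^i$-component of (\ref{linear}) has a periodic solution.

For the stable and unstable components, put
$$\xi^s_j=\sum_{m<j}A_{j-1}\cdots A_{m+1}\,c^s_m,\qquad
\xi^u_j=-\sum_{m\geq j}(A_m\cdots A_j)^{-1}c^u_m.$$
Here $c_m$ is extended to all $m\in\mathbb{Z}$ by zero in case (i), so that $\xi^s_0=0$ and $\xi^u_n=0$, and periodically in case (ii).
Both sums have norm at most $LC_0(1-\lambda)^{-1}\max_m|c_m|$.
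If $I=\{1,\dots,k\}$, the vectors $\xi_0,\xi_n$ have no center components, and the last estimate follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{main}]
Put $K=2C_1C_2+1$.
Since the pseudo-orbit is subordinate to $\chi$, (\ref{jumpfield}) gives $Z_j\in\mathcal{Y}$ with $\|Z_j\|\leq C_1\delta$ and $f_{\chi Z_j}(x_j)=x_{j+1}$; we take $Z_j=0$ if there is no jump at $j$.
Define
$$g_j^{t,\tau}=f_{\chi\,((1-t)Z_j+X_\tau)}.$$
Let $\mathcal{S}$ be the set of all $(t,\tau,z_0,\dots,z_n)\in[0,1]\times\mathbb{R}^k\times M^{n+1}$ such that
\begin{gather}
z_{j+1}=g_j^{t,\tau}(z_j)\quad(0\leq j<n),\label{orbit}\\
f(z_j)\in\supp\chi\quad\mbox{for some } 0\leq j<n,\label{visit}\\
|\tau|\leq K\delta t,\label{small}\\
d(z_0,x_0),\ d(z_n,x_n)\leq K\delta t.\label{pin}
\end{gather}
We also include in the definition of $\mathcal{S}$ those of the conditions $z_n=z_0$, $z_0\in D^u(p)$, $z_n\in D^s(q)$ which are to be imposed.
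The set $\mathcal{S}$ is compact.
It contains $(0,0,x_0,\dots,x_n)$, because there is a jump.
Choose an element of $\mathcal{S}$ with maximal $t$, and put $\chi_j=\chi(f(z_j))$.

If $t=1$, or if all $\chi_j$ vanish, then $z_0,\dots,z_n$ is an orbit of $f_{\chi X_\tau}$.
It meets $\supp\chi$ by (\ref{visit}), since $f_{\chi X_\tau}\circ f^{-1}$ preserves $\supp\chi$.
In these cases the proof is complete.
We assume that $t<1$ and that some $\chi_j$ is positive, and derive a contradiction.

If $\delta_\chi$ is small, the maps $g_j=g_j^{t,\tau}$ belong to $\mathcal{U}$, and $z_0,\dots,z_n$ lies in $V$ by Lemma \ref{stay}.
Extend the sequence to all $j\in\mathbb{Z}$ as follows.
In case (i), extend it periodically.
At an end which is constrained to lie in $D^u(p)$ or $D^s(q)$, use the backward or forward $f$-orbit of that end.
At a free end, jump to an orbit in $\Lambda$.
Now apply Lemma \ref{cones}.
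If $z_0$ is constrained, it is not on $\partial D^u(p)$ by (\ref{pin}).
Moreover $E^u_0$ is tangent to $D^u(p)$, because its vectors tend to zero under backward iteration.
The same holds for $z_n$, $E^s_n$ and $D^s(q)$.

Let $P_j$ be the derivative of $\exp_{f(z_j)}$ at the vector $\chi_j((1-t)Z_j+X_\tau)(f(z_j))$.
The linearization of (\ref{orbit}) in the direction $(\dot t,\theta,\xi_0,\dots,\xi_n)$ is the equation (\ref{linear}), with
$$I=\{1,\dots,k\},\qquad v^i_j=P_jX_i(f(z_j)),\qquad b_j=-\dot t\,\chi_jP_jZ_j(f(z_j)).$$
For small $\delta_\chi$, we have $\|P_j\|\leq 2$ and $|v^i_j-X_i(z_{j+1})|\leq\eta$.
As $E^i$ is untwisted, (P) holds with the positive unit vectors of the lines $E^i_j$.
All these requirements on $\delta_\chi$ are independent of $n$.

Lemma \ref{shift} solves (\ref{linear}) for arbitrary $b_j$, with $\xi_0,\xi_n$ tangent to the imposed conditions.
Thus, in local charts, the equations (\ref{orbit}) have surjective derivative on the manifold defined by those conditions.
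Their solutions form a $C^1$ submanifold near our point.
For $\dot t=1$ we have $|b_j|\leq 2C_1\delta\chi_j$.
By Lemma \ref{shift} again, this submanifold has a tangent vector with
$$\dot t=1,\qquad |\theta|,\ |\xi_0|,\ |\xi_n|\leq 2C_1C_2\delta<K\delta.$$
Move a short distance along a $C^1$ curve in the submanifold with this initial velocity.
Then $t$ increases, and (\ref{small}) and (\ref{pin}) remain true.
So does (\ref{visit}), since some $\chi_j$ is positive.
This contradicts the maximality of $t$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Th1}]
If there is no jump, take $\tau=0$ and $z_j=x_j$.
Otherwise apply Proposition \ref{main} with $\chi\equiv 1$.
\end{proof}

\section{Connecting and closing in the $C^r$ topology}

We now deduce Theorems \ref{Th2}, \ref{Th3} and \ref{Th4}.
They correspond to different choices of the function $\chi$.

\subsection{Points and invariant manifolds}
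To connect invariant manifolds, we first move the jumps away from the periodic orbits.

\begin{lemma}\label{manifold}
Let $\Lambda$ be as in Theorem \ref{Th1}, and let $p\in\Lambda$ be a hyperbolic periodic point.
Suppose that $y\in\Lambda$ is not on the orbit of $p$ and that $p\dashv y$.
Then each of the following can be achieved by an arbitrarily $C^r$-small perturbation of $f$.
\begin{enumerate}
\item $W^u(p)$ meets a given neighborhood of $y$, and $f$ is unchanged near the orbit of $p$.
\item If $y=q$ is a hyperbolic periodic point, $W^u(p)$ meets $W^s(q)$, and $f$ is unchanged near the orbits of $p$ and $q$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $O$ be the orbit of $p$ in case (i), and the union of the two orbits in case (ii).
By the shadowing lemma for hyperbolic sets, $O$ has a compact neighborhood $Q$ in which every $\delta$-pseudo-orbit, finite or infinite, is shadowed by an orbit within a constant multiple of $\delta$, for small $\delta$.
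In case (i) we take $y\notin Q$.

Take a $\delta$-pseudo-orbit from $p$ to $y$.
Continue it backward by the orbit of $p$, and in case (ii) forward by the orbit of $q$.
Replace each maximal string of consecutive points in $Q$ by a shadowing orbit segment.
The result is a $C'\delta$-pseudo-orbit $\{x_j\}$, with $C'$ independent of $\delta$.
It can have a jump at $j$ only if the original point with index $j$ or $j+1$ was outside $Q$.
Since $O$ is invariant, $d(f(x_j),O)\geq c$ at every jump, where $c>0$ is independent of small $\delta$.

Fix $\chi$ which vanishes near $O$ and equals $1$ at distance at least $c$ from $O$.
Fix $D^u(p)$, and in case (ii) also $D^s(q)$.
The pseudo-orbit $\{x_j\}$ is subordinate to $\chi$.
Its first string is a backward orbit which stays close to the orbit of $p$, and so lies in $W^u(p)$.
We can therefore truncate it to begin at a point of $D^u(p)$ as close to $p$ as we like.
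In case (ii) we truncate its last string in $D^s(q)$ in the same way.
If no jump remains, $f$ itself has the required property.
Otherwise Proposition \ref{main}\,(ii) shows that some $f_{\chi X_\tau}$ with $|\tau|\leq KC'\delta$ has it, provided that $\delta$ is small.
Since $\chi$ is fixed, this map tends to $f$ in $\Diff^r(M)$ as $\delta\to 0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Th2}]
Part (ii) is Lemma \ref{manifold}\,(ii).
For (i), apply Theorem \ref{Th1} to $\delta$-pseudo-orbits from $x$ to $y$, taking $z_n=z_0$ if $x=y$.
As $\delta\to 0$, we have $f_{X_\tau}\to f$, $z_0\to x$ and $z_n\to y$.
Choose smooth diffeomorphisms $h$, tending to the identity in the $C^\infty$ topology, with $h(z_0)=x$ and $h(z_n)=y$.
Then $g=h\circ f_{X_\tau}\circ h^{-1}$ satisfies $g^n(x)=y$, and $g\in\mathcal{N}$ for small $\delta$.
\end{proof}

\subsection{Proof of Theorem \ref{Th3}}
The Baire arguments are those of the $C^1$ theory, see \cite{BC, MP}.
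Let $\mathcal{R}$ be the set of Kupka--Smale diffeomorphisms $f$ with the properties (a)--(c) below.
Here $U,U'$ range over a countable base of $M$, and $p_g$ is the continuation of a periodic point $p$ of $f$.
\begin{itemize}
\item[(a)]
If $f$ is a $C^r$ limit of maps with a hyperbolic periodic point in $U$, then $f$ has one.
If $f$ is a $C^r$ limit of maps for which a forward iterate of $U$ meets $U'$, then this is true for $f$.
\item[(b)]
The compact sets $\overline{W^u(p_g)}$, $\overline{W^s(p_g)}$ and $H(p_g)$ depend continuously on $g$ at $g=f$.
\item[(c)]
If $p,q$ are periodic and $q\dashv p$, then $q_g\dashv p_g$ for all $g$ near $f$.
\end{itemize}
The conditions on a map in (a) are open, the sets in (b) are lower semicontinuous, and the relation in (c) is closed.
Hence $\mathcal{R}$ is residual.
The closure of the forward orbit of $x$ is lower semicontinuous in $x$.
Let $M_f$ be the residual set of points all of whose iterates are points of continuity of this closure.
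We apply the preceding results with $\Lambda=C$.

(i)
By Theorem \ref{Th2}\,(i), any $x\in C$ can be made periodic by a $C^r$-small perturbation.
A further small perturbation makes it hyperbolic.
Now apply (a).

(ii)
The inclusion $H(p)\subset C$ always holds.
Let $y\in C$ be outside the orbit of $p$.
Lemma \ref{manifold}\,(i), applied to $f$ and to $f^{-1}$, together with (b) shows that
$$y\in\overline{W^u(p)}\cap\overline{W^s(p)}.$$
Let $U$ be a small neighborhood of $y$ which misses the orbit of $p$.
Fix $\chi$ with support in $U$ and equal to $1$ near $y$.
For small $\delta$, choose $a\in W^u(p)$ and $b\in W^s(p)$ within $\delta/2$ of $y$.
Then
$$f^{-m}(a),\dots,f^{-1}(a),\,b,\dots,f^{m'}(b)$$
is a $\delta$-pseudo-orbit subordinate to $\chi$.
For suitable large $m,m'$, its ends lie in $D^u(p)$ and $D^s(p)$, close to $p$.
If $a=b$, this point is homoclinic.
Otherwise Proposition \ref{main}\,(ii) gives a $C^r$-small perturbation with a homoclinic orbit of $p$ which meets $\supp\chi\subset U$.
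In either case a further small perturbation makes the intersection transverse.
As $U$ is arbitrary, (b) gives $y\in H(p)$.

(iii)
Fix $c\in C$, and let $y$ satisfy $c\dashv y$ and $d(y,C)\leq\sigma$.
For all large $m$, the point $f^m(x)$ is within $\sigma$ of $C$, and $f^m(x)\dashv y$.
By Theorem \ref{Th1} and (a), every neighborhood of $y$ is met by forward $f$-orbits starting arbitrarily close to $f^m(x)$.
Since $x\in M_f$, the point $y$ lies in the closure of the forward orbit of $f^m(x)$.
This holds for all large $m$, so $y\in\omega(x)$.
Taking $y\in C$, we obtain $\omega(x)=C$.
We also see that $c\dashv y$ is impossible when $0<d(y,C)\leq\sigma$.

Suppose now that $c\dashv y'$ for some $y'\notin C$.
Choose $0<\varepsilon<d(y',C)$ with $\|Df\|\varepsilon\leq\sigma$.
On a $\delta$-pseudo-orbit from $c$ to $y'$, take the first point at distance at least $\varepsilon$ from $C$.
A limit $y$ of these points as $\delta\to 0$ satisfies $c\dashv y$ and $\varepsilon\leq d(y,C)\leq\sigma$, which has just been excluded.
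Thus $C$ is a quasi-attractor.

(iv)
Let $p,q\in C$ be periodic, with $\dim W^u(p)>\dim W^u(q)$.
Theorem \ref{Th2}\,(ii) creates an intersection of $W^u(p)$ with $W^s(q)$.
The sum of their dimensions exceeds $\dim M$.
So there is $g$, arbitrarily $C^r$-close to $f$, for which they have a transverse intersection.
By (c), $p_g$ and $q_g$ belong to one chain recurrence class of $g$.
Lemma \ref{stay}, which holds for any neighborhood of $C$, shows that this class is close to $C$.
Hence it is partially hyperbolic with split center and has no twisted bundle.
Applying Theorem \ref{Th2}\,(ii) to $g$, we connect $W^u(q_g)$ with $W^s(p_g)$, while the transverse intersection persists.
\hspace*{\fill}$\square$

\subsection{Proof of Theorem \ref{Th4}}
As in \cite{GS}, an orientation-reversing return makes a shift unnecessary.
With several center lines, we combine returns so as to reverse all the troublesome lines at once.

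Take a ball $U_0\subset V$ centered at $x$, of radius less than $\sigma$, and orient every $E^i$ on $U_0$.
For the untwisted bundles we use the orientations already chosen.
Let $X_i$ be a smooth vector field on $M$ which differs on $U_0$ by at most $\eta$ from the positive unit vector of $E^i$.

A \textit{return} to an open ball $U\subset U_0$ centered at $x$ is an orbit segment $z,f(z),\dots,f^m(z)$ with $m\geq 1$ and both ends in $U$.
Returns exist because $x$ is non-wandering, and they lie in $V$ by Lemma \ref{stay}.
Each return has a \textit{sign} in the group $\{\pm 1\}^k$, whose $i$-th entry is $+1$ exactly when the transport along it preserves the orientation of $E^i$.
Let $G(U)$ be the subgroup generated by these signs.
It decreases as $U$ shrinks, and so equals a fixed group $G$ for all small $U$.

Let $I$ be the set of $i$ such that all elements of $G$ have $i$-th entry $+1$.
An index outside $I$ belongs to a twisted bundle, so there are at most two such indices.
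A group is not the union of two proper subgroups.
Hence there is $\gamma\in G$ with
\begin{equation}\label{gamma}
\gamma_i=-1\quad\mbox{for every } i\notin I.
\end{equation}

Fix a small ball $U$ with $G(U)=G$, and fix $\chi$ with support in $U$ and equal to $1$ near $x$.
For small $\delta$, write $\gamma$ as a non-empty product of signs of returns to the ball of radius $\delta/2$ about $x$; if $\gamma$ is the identity, use one return twice.
Omit the last point of each of these returns and join them cyclically.
We obtain a $\delta$-pseudo-orbit $x_0,\dots,x_n=x_0$ which is subordinate to $\chi$ and satisfies $\chi(f(x_{n-1}))=1$.

Define $Z_j$, $K$ and $g_j^{t,\tau}$ as in the proof of Proposition \ref{main}, now with $\tau\in\mathbb{R}^I$.
Consider the solutions of (\ref{orbit}), (\ref{visit}) and (\ref{small}) with $0\leq t\leq 1$ and $z_n=z_0$.
We do not impose (\ref{pin}).
For small $\delta$, such a solution is a closed $2\sigma$-pseudo-orbit of $f$ passing through $U$, and so lies in $V$ by Lemma \ref{stay}.
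Transport once around it defines a sign in $\{\pm 1\}^k$, which is locally constant on the set of solutions.
Let $\mathcal{S}'$ be the set of solutions with sign $\gamma$.
It is compact and contains $(0,0,x_0,\dots,x_n)$.
Choose an element of $\mathcal{S}'$ with maximal $t$, and put $\chi_j=\chi(f(z_j))$.

Suppose that $t<1$ and that some $\chi_j$ is positive.
Extend the sequence periodically, and let $j<j'$ be consecutive indices with $f(z_j),f(z_{j'})\in\supp\chi$.
Then
$$z_{j+1},\dots,z_{j'},f(z_{j'})$$
is a return to $U$, and so preserves the orientation of $E^i$ for every $i\in I$.
The maps $g_j^{t,\tau}\circ f^{-1}$ are $C^1$-close to the identity, and preserve these orientations on $U$ as well.
Thus, for $i\in I$, an orientation of the lines $E^i_j$ which is invariant and is positive at one visit to $\supp\chi$ is positive at all of them.
This proves (P).
By (\ref{gamma}), Lemma \ref{shift}\,(ii) applies.
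As in the proof of Proposition \ref{main}, the closed solutions of (\ref{orbit}) form a $C^1$ submanifold near our point, with a tangent vector satisfying $\dot t=1$ and $|\theta|<K\delta$.
Moving in this direction gives an element of $\mathcal{S}'$ with larger $t$, a contradiction.

Therefore $t=1$ or all $\chi_j$ vanish.
In both cases $z_0,\dots,z_n$ is a periodic orbit of $f_{\chi X_\tau}$ which meets $U$.
As $\delta\to 0$, the map $f_{\chi X_\tau}$ tends to $f$ in $\Diff^r(M)$.
Since $U$ can be taken arbitrarily small, there are diffeomorphisms converging to $f$ with periodic points converging to $x$.
Conjugating them as in the proof of Theorem \ref{Th2} makes $x$ itself periodic.
\hspace*{\fill}$\square$

\begin{thebibliography}{99}

\bibitem{BC}
C. Bonatti and S. Crovisier, \textit{R\'ecurrence et g\'en\'ericit\'e}, Invent. Math. \textbf{158} (2004), 33--104.

\bibitem{BDV}
C. Bonatti, L. J. D\'{\i}az and M. Viana, \textit{Dynamics beyond uniform hyperbolicity}, Encyclopaedia Math. Sci. \textbf{102}, Springer, 2005.

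\bibitem{BGHP}
C. Bonatti, A. Gogolev, A. Hammerlindl and R. Potrie, \textit{Anomalous partially hyperbolic diffeomorphisms III: abundance and incoherence}, Geom. Topol. \textbf{24} (2020), 1751--1790.

\bibitem{CKY}
E. M. Coven, I. Kan and J. A. Yorke, \textit{Pseudo-orbit shadowing in the family of tent maps}, Trans. Amer. Math. Soc. \textbf{308} (1988), 227--241.

\bibitem{CSY}
S. Crovisier, M. Sambarino and D. Yang, \textit{Partial hyperbolicity and homoclinic tangencies}, J. Eur. Math. Soc. \textbf{17} (2015), 1--49.

\bibitem{GS}
S. Gan and Y. Shi, \textit{$C^r$-closing lemma for partially hyperbolic diffeomorphisms with 1D-center bundle}, Adv. Math. \textbf{407} (2022).

\bibitem{Ha}
S. Hayashi, \textit{Connecting invariant manifolds and the solution of the $C^1$ stability and $\Omega$-stability conjectures for flows}, Ann. of Math. \textbf{145} (1997), 81--137.

\bibitem{Hu}
M. Hurley, \textit{Attractors: persistence, and density of their basins}, Trans. Amer. Math. Soc. \textbf{269} (1982), 247--271.

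\bibitem{KS}
S. Kiriki and T. Soma, \textit{Parameter-shifted shadowing property for geometric Lorenz attractors}, Trans. Amer. Math. Soc. \textbf{357} (2005), 1325--1339.

\bibitem{MP}
C. A. Morales and M. J. Pacifico, \textit{Lyapunov stability of $\omega$-limit sets}, Discrete Contin. Dyn. Syst. \textbf{8} (2002), 671--674.

\bibitem{NY}
H. E. Nusse and J. A. Yorke, \textit{Is every approximate trajectory of some process near an exact trajectory of a nearby process?}, Comm. Math. Phys. \textbf{114} (1988), 363--379.

\bibitem{Pe}
M. M. Peixoto, \textit{Structural stability on two-dimensional manifolds}, Topology \textbf{1} (1962), 101--120.

\bibitem{Pu}
C. C. Pugh, \textit{The closing lemma}, Amer. J. Math. \textbf{89} (1967), 956--1009.

\bibitem{HHU}
F. Rodriguez Hertz, M. A. Rodriguez Hertz and R. Ures, \textit{A non-dynamically coherent example on $\mathbb{T}^3$}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{33} (2016), 1023--1032.

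\bibitem{SW}
Y. Shi and X. Wang, \textit{$C^r$-chain closing lemma for certain partially hyperbolic diffeomorphisms}, Ergodic Theory Dynam. Systems \textbf{44} (2024).

\bibitem{Sm}
S. Smale, \textit{Mathematical problems for the next century}, Math. Intelligencer \textbf{20} (1998), no.~2, 7--15.

\end{thebibliography}

\end{document}
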